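\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cC}{\mathcal C}

\begin{document}
\title{Log-periodic singularities for the polyharmonic Lane--Emden equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
By a theorem of Gidas and Spruck, non-removable isolated singularities of positive solutions of $-\Delta u=u^p$ follow a universal power law when $p$ lies between the Serrin and Sobolev exponents. We prove that this theorem does not extend to $(-\Delta)^m u=u^p$ for general $m$. For every $m\ge120$ there are dimensions and intervals of subcritical exponents for which some singular solutions oscillate periodically in $\log|x|$ around the power law. For supercritical exponents and $m\ge20$ we obtain a continuum of smooth, stable, radial entire solutions with the same oscillation at infinity. For $m\le4$ we prove that radial solutions cannot oscillate in this way. The examples come from a global bifurcation argument.
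\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Motivation and earlier work}

We consider positive solutions of the polyharmonic Lane--Emden equation
\begin{equation}\label{LE}
(-\Delta)^m u=u^p
\end{equation}
in $\R^n$ or in a punctured domain of $\R^n$, where $m\ge1$ is an integer and $n>2m$. The Serrin and Sobolev exponents are
\[
p_0=\frac{n}{n-2m},\qquad p_S=\frac{n+2m}{n-2m}.
\]
We always assume $p>p_0$ and write
\begin{equation}\label{ab}
a=\frac{2m}{p-1},\qquad b=n-2m-a .
\end{equation}
Then $a,b>0$, and $p<p_S$ if and only if $a>b$. The equation is invariant under the rescaling $u\mapsto\lambda^a u(\lambda\,\cdot)$. Since
\begin{equation}\label{P}
(-\Delta)^m|x|^{-z}=P(z)|x|^{-z-2m},\qquad P(z)=\prod_{j=0}^{m-1}(z+2j)(n-2m-z+2j),
\end{equation}
it has the power law solution $A|x|^{-a}$, where $A^{p-1}=P(a)$.

For $m=1$ and $p_0<p<p_S$, Gidas and Spruck \cite{GS} proved that a positive solution in $B_1\setminus\{0\}$ either has a removable singularity or satisfies
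\begin{equation}\label{GS}
\lim_{x\to0}|x|^a u(x)=A .
\end{equation}
At $p=p_S$ this fails because of the Fowler solutions, for which $|x|^a u$ is periodic in $\log|x|$. See \cite{CGS} for $m=1$, \cite{FK} for $m=2$ and \cite{JX} for general $m$. At that exponent the radial equation is Hamiltonian in the variable $\log|x|$.

The extension of \eqref{GS} to higher order has proceeded one order at a time. The case $m=2$ is treated in \cite{Y,HLY} and the case $m=3$ in \cite{AW}, by means of monotone quantities of Pohozaev type. For arbitrary $m$ and $p_0<p<p_S$ one has the bound $u\le C|x|^{-a}$ near the origin \cite{Li,HLY}. It is also shown in \cite{Li}, following \cite{JX}, that solutions with $(-\Delta)^i u\ge0$ for $1\le i\le m-1$ satisfy
\begin{equation}\label{sym}
u(x)=\bar u(|x|)\big(1+O(|x|^\delta)\big)\quad\text{as }x\to0
\end{equation}
with $\delta=1$, where $\bar u$ is the spherical mean. To the best of our knowledge, it has remained open whether \eqref{GS} holds for all $m$.

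A parallel question arises for $p>p_S$. If $m=1$ or $m=2$, the positive radial entire solution is unique up to rescaling, and $|x|^a u\to A$ at infinity \cite{JL,GG}. The classification of stable solutions of higher order equations rests on monotonicity formulas which force blow-down limits to be homogeneous. Such formulas were found in \cite{DDWW} for $m=2$, and in \cite{LWZ} for higher $m$ under restrictions on the parameters.

We show that all these statements fail when $m$ is large. The idea comes from the work of Ferreira, Lukkarinen, Nota and Vel\'azquez \cite{FLNV} on the Smoluchowski coagulation equation. They pass to the logarithmic variable, in which the power law becomes a constant. They then choose a kernel concentrated near Dirac masses so that the symbol of the linearization has a real zero, and they bifurcate periodic solutions from it. In \eqref{LE} there is no kernel to choose. However, if $m$ and $n$ are large and $p\neq p_S$, the Green function of $(-\Delta)^m$ in the logarithmic variable is itself close to a Dirac mass located away from the origin. It acts as a delay, and this produces oscillations.

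The other tools are classical. The radial equation is a monotone cyclic feedback system in the sense of \cite{MPS}, and Hopf bifurcation in long positive feedback loops is a known phenomenon \cite{Se}. We make the bifurcation global by following a nodal property along a continuum, as in \cite{Ra}, using the variation diminishing principle on the circle \cite{MSW}. The entire solutions are built in the same way as monostable fronts \cite{Di,We}. The result for low orders uses a multiplier of the type introduced by Zames and Falb \cite{ZF} in control theory.

\subsection{Main results}

Put $a_j=a+2j$ and $b_j=b+2j$ for $0\le j\le m-1$, and define
\begin{equation}\label{R}
R(\xi)=\prod_{j=0}^{m-1}\Big(1-\frac{i\xi}{a_j}\Big)\Big(1+\frac{i\xi}{b_j}\Big),\qquad
\vartheta(\xi)=\sum_{j=0}^{m-1}\Big(\arctan\frac{\xi}{b_j}-\arctan\frac{\xi}{a_j}\Big).
\end{equation}
Thus $R=|R|e^{i\vartheta}$. On $[0,\infty)$ the modulus $|R|$ increases strictly from $1$ to $\infty$. Let $k_0>0$ be the unique number with $|R(k_0)|=p$, and set
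\[
\Theta=|\vartheta(k_0)| .
\]

\begin{theorem}\label{main}
Let $L\ge1$ be an integer with $\Theta>2\pi L$. Then \eqref{LE} has solutions
\[
U_\ell(x)=A|x|^{-a}V_\ell(\log|x|),\qquad \ell=1,\dots,L,
\]
in $\R^n\setminus\{0\}$, where the $V_\ell$ are smooth, positive, nonconstant periodic functions with pairwise different minimal periods. They satisfy $(-\Delta)^iU_\ell>0$ for $0\le i\le m$, and they do not satisfy \eqref{GS}. The inequality $\Theta>2\pi$ holds in each of the following cases.
\begin{itemize}
\item[\rm(A)] $m\ge120$, $n=\lfloor 22m/5\rfloor$ and $p=2$. Here $p_0<p<p_S$.
\item[\rm(B)] $m\ge20$, $p=1+m/2$ and $n$ is sufficiently large. Here $p>p_S$.
\item[\rm(C)] $p>1$ is fixed, $n/(2m)\to\nu$ with $\nu>\frac p{p-1}$ and $\nu\ne\frac{p+1}{p-1}$, and $m$ is sufficiently large. In this case $\Theta/\sqrt m$ has a positive limit.
\end{itemize}
\end{theorem}

For example, the Gidas--Spruck theorem is false for $\Delta^{120}u=u^2$ in $\R^{528}$. Since $\Theta$ is continuous in $p$, each example persists for an open interval of exponents. Case (C) covers every subcritical and every supercritical limiting ratio $\nu$, and gives at least $c\sqrt m$ different singular profiles.

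The next result requires the condition
\begin{equation}\label{H}
p\,(1+2m)^{p-1}P(a)<P\Big(\frac{a+b}2\Big),
\end{equation}
which also holds in (A), (B) and (C). A solution is called stable if $\int|(-\Delta)^{m/2}\eta|^2\ge p\int u^{p-1}\eta^2$ for all $\eta\in C_c^\infty(\R^n)$.

\begin{theorem}\label{entire}
Assume $\Theta>2\pi$ and \eqref{H}, and let $U$ be one of the solutions constructed in Theorem \ref{main}.
\begin{itemize}
\item[\rm(i)] If $p>p_S$, there is a continuum of positive, radial, stable solutions $u\in C^\infty(\R^n)$ of \eqref{LE} with $u/U\to1$ as $|x|\to\infty$. No two of them are related by rescaling.
\item[\rm(ii)] If $p<p_S$, there are positive radial solutions in $\R^n\setminus\{0\}$ with $u/U\to1$ as $x\to0$ and $u=O(|x|^{2m-n})$ as $|x|\to\infty$.
\end{itemize}
\end{theorem}

In the opposite direction we prove the following.

\begin{theorem}\label{rigid}
Let $p\ne p_S$, and assume that $m\le4$ or $|a-b|\le8$.
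\begin{itemize}
\item[\rm(i)] Let $u$ be a positive solution in $B_1\setminus\{0\}$ which satisfies \eqref{sym} for some $\delta>0$. Then either the singularity is removable or \eqref{GS} holds.
\item[\rm(ii)] Every positive radial solution in $\R^n$ satisfies $|x|^au(x)\to A$ as $|x|\to\infty$.
\end{itemize}
\end{theorem}

\begin{remark}
Let $\mathcal E(u,r)$ be a quantity which is monotone in $r$ on solutions and satisfies $\mathcal E(\lambda^au(\lambda\,\cdot),r)=\mathcal E(u,\lambda r)$. Then $\mathcal E(U_\ell,r)$ is periodic in $\log r$, hence constant. So if $\Theta>2\pi$, no monotonicity formula can single out the homogeneous solutions. By Theorem \ref{entire}(i), even blow-down limits of smooth stable solutions need not be homogeneous.
\end{remark}

\begin{remark}
The numbers $120$ and $20$ have not been optimized. We do not determine the least order at which \eqref{GS} fails, and we do not claim that $\Theta>2\pi$ is necessary. If a weight $|x|^\sigma$ is allowed in the equation, the least order is exactly $m=5$ (Remark \ref{weight}).
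\end{remark}

\subsection{Plan of the paper and notation}

Section \ref{s2} contains the reformulation of the problem, the linear analysis and the proof of Theorem \ref{main}. Theorems \ref{entire} and \ref{rigid} are proved in Sections \ref{s3} and \ref{s4}. The estimates needed in cases (A)--(C) are postponed to Section \ref{s5}.

For a $2\pi$-periodic function $h$ we write $\hat h_j=\frac1{2\pi}\int_0^{2\pi}h(y)e^{-ijy}dy$. We denote by $S(h)$ its number of sign changes on the circle. This is the supremum of the even numbers $2r$ for which $h$ takes nonzero values of alternating sign at some points $y_1<\dots<y_{2r}<y_1+2\pi$. The function $S$ is lower semicontinuous under uniform convergence. The indicator function of a set $I$ is $\chi_I$.

\section{Proof of the main result}\label{s2}

\subsection{The equation in the logarithmic variable}

Write $u=A|x|^{-a}v(t)$ with $t=\log|x|$. By \eqref{P}, equation \eqref{LE} becomes
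\begin{equation}\label{ode}
\cL v=v^p,\qquad \cL=\prod_{j=0}^{m-1}\Big(1-\frac{\partial_t}{a_j}\Big)\Big(1+\frac{\partial_t}{b_j}\Big).
\end{equation}
The power law corresponds to $v=1$, and $\cL e^{i\xi t}=R(\xi)e^{i\xi t}$. All our statements about \eqref{ode} hold for arbitrary $a,b>0$ and $p>1$, whether or not they are related by \eqref{ab}. The reflection $t\mapsto-t$ exchanges $a$ and $b$ and preserves $\Theta$.

For $\gamma\ne0$ let $E_\gamma(t)=|\gamma|e^{-\gamma t}\chi_{\{\gamma t>0\}}$. This probability density is the Green function of $1+\gamma^{-1}\partial_t$. Hence the Green function of $\cL$ is the positive continuous probability density
\[
K=E_{-a_0}*\dots*E_{-a_{m-1}}*E_{b_0}*\dots*E_{b_{m-1}} .
\]
Since $\cL$ has no nonzero bounded null function, $v=K*\cL v$ whenever $v$ and $\cL v$ are bounded. We have
\begin{equation}\label{lap}
\int_\R K(t)e^{\mu t}dt=\prod_{j}\frac{a_jb_j}{(a_j+\mu)(b_j-\mu)}=\frac{P(a)}{P(a+\mu)},\qquad -a<\mu<b .
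\end{equation}
Writing $K=E_{-a}*K_1$ gives $e^{-at}K(t)=a\int_t^\infty e^{-as}K_1(s)\,ds$. Thus
\begin{equation}\label{tail}
e^{-at}K(t)\ \text{ is bounded and nonincreasing,}
\end{equation}
and similarly $e^{bt}K(t)$ is bounded.

\begin{lemma}\label{decay}
Let $v\ge0$ be bounded and continuous, with $v(t)\to0$ as $t\to-\infty$. Suppose that $v\le C K*(v^p+\chi_{(t_0,\infty)})$. Then $v\le C'e^{at}$.
\end{lemma}

\begin{proof}
Fix $\gamma\in(a/p,a)$. By \eqref{lap}, $K*e^{\gamma t}=c_\gamma e^{\gamma t}$ with $c_\gamma<\infty$. Take $0<\varepsilon<\min\{1,1/c_\gamma\}$. The hypotheses give $v\le\varepsilon K*v+C_\varepsilon e^{\gamma t}$. Iterating, we get $v\le\varepsilon^i\sup v+C_\varepsilon(1-\varepsilon c_\gamma)^{-1}e^{\gamma t}$ for every $i$, so $v=O(e^{\gamma t})$. As $p\gamma>a$, the function $e^{-at}(v^p+\chi_{(t_0,\infty)})$ is integrable. The claim now follows from \eqref{tail}.
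\end{proof}

We will also use that a bounded solution of \eqref{LE} in a punctured ball has a removable singularity. Indeed, cutting off a test function at distance $\varepsilon$ from the origin produces an error $O(\varepsilon^{n-2m})$. So the equation holds in the sense of distributions in the whole ball, and elliptic regularity applies.

\subsection{The linearization at the constant solution}

The symbol of the linearization of \eqref{ode} at $v=1$ is $R(\xi)-p$. It has a real zero if and only if $\Theta\in2\pi\Z$. If $a>b$, it follows from \eqref{R} that
\begin{equation}\label{theta}
0<\vartheta(\xi)<\min\Big\{\frac{m\pi}2,\frac{m\xi}b\Big\}\quad\text{for }\xi>0,\qquad \lim_{\xi\to\infty}\vartheta(\xi)=0 .
\end{equation}
In particular, $\Theta>2\pi$ implies $m\ge5$.

The mean of $K$ is $\sum_j(b_j^{-1}-a_j^{-1})$ and its variance is $\sum_j(a_j^{-2}+b_j^{-2})$. In case (C) the mean has a nonzero limit, while the variance is $O(1/m)$. Therefore $R$ winds many times around the origin before its modulus reaches $p$. The precise statement, proved in Section \ref{s5}, is as follows.

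\begin{proposition}\label{symbol}
In cases {\rm(A)}, {\rm(B)} and {\rm(C)} we have $\Theta>2\pi$, and \eqref{H} holds. In case {\rm(C)}, $\Theta/\sqrt m$ has a positive limit.
\end{proposition}

In order to keep $m,n,p$ fixed, we introduce an artificial shift $\varphi$. We look for $2\pi$-periodic functions of $y=kt$ such that
\begin{equation}\label{shift}
(\cL_k v)(y)=v(y+\varphi)^p,\qquad \cL_k=\prod_{j=0}^{m-1}\Big(1-\frac{k\partial_y}{a_j}\Big)\Big(1+\frac{k\partial_y}{b_j}\Big).
\end{equation}
For $\varphi\in2\pi\Z$ they give solutions of \eqref{ode}. The linearization of \eqref{shift} at $v=1$ reads
\begin{equation}\label{lin}
\big(R(jk)-pe^{ij\varphi}\big)\hat w_j=0,\qquad j\in\Z .
\end{equation}
It has a solution with $\hat w_1\neq0$ exactly when $k=k_0$ and $\varphi\in\vartheta(k_0)+2\pi\Z$. In that case $\hat w_j=0$ for $j\ne\pm1$, because $|R|$ is even and strictly increasing on $[0,\infty)$.

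\subsection{Global bifurcation of periodic solutions}

We need two elementary facts about sign changes.

\begin{lemma}\label{nodal}
Let $h$ be smooth and $2\pi$-periodic, and suppose that it takes both signs. If $S(\cL_kh)\le2$, then $h$ has exactly two zeros in a period, and both are simple.
\end{lemma}

\begin{proof}
Up to a nonzero constant, $\cL_k$ is a product of $2m\ge2$ factors $\partial_y+c_i$ with $c_i\in\R$. The mean value theorem applied to $e^{cy}g$ shows that $S(g'+cg)\ge S(g)$ for every periodic $C^1$ function $g$. Hence $S(h)\le2$.

Suppose that $h(y_0)=h'(y_0)=0$, and let $I=(y_0,y_0+2\pi)$. The function $h$ vanishes at the ends of $I$ and takes both signs in $I$. So $h_1=h'+c_1h$ has alternating signs at three points of $I$. Since $h_1$ also vanishes at the ends, $h_2=h_1'+c_2h_1$ has alternating signs at four points of $I$. Then $S(\cL_kh)\ge S(h_2)\ge4$, a contradiction. Thus all zeros are simple, and their number is $S(h)=2$.
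\end{proof}

\begin{lemma}\label{fourier}
If $g\in C^1$ is $2\pi$-periodic, $S(g')\le2$ and $\hat g_1=0$, then $g$ is constant.
\end{lemma}

\begin{proof}
Otherwise there are $y_0\in\R$ and $d\in(0,\pi)$ such that $g'\ge0$ on $[y_0-d,y_0+d]$ and $g'\le0$ on the complementary arc. Then $\int_0^{2\pi}g'(y)\,(\cos(y-y_0)-\cos d)\,dy>0$. But this integral vanishes when $\hat g_1=0$.
\end{proof}

We use the Leray--Schauder continuation theorem in the following form \cite{LS,Ra}. Let $Z$ be a Banach space, and let $\mathcal T:[0,\infty)\times Z\to Z$ be continuous and map bounded sets to precompact sets. Let $z_0$ be an isolated fixed point of $\mathcal T(0,\cdot)$ with nonzero index. Then the connected component of $\{(s,z):z=\mathcal T(s,z)\}$ through $(0,z_0)$ is unbounded or contains a point $(0,z_1)$ with $z_1\ne z_0$.

\begin{proposition}\label{periodic}
Let $\ell\ge1$ be an integer with $2\pi\ell<\Theta$. Then \eqref{ode} has a positive nonconstant periodic solution $V\le1+2m$ whose minimal period $2\pi/k$ satisfies $\big||\vartheta(k)|-2\pi\ell\big|<\pi$.
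\end{proposition}

\begin{proof}
Since $\Theta\neq0$ we have $a\ne b$. By reflection we may assume $a>b$.

\emph{Step 1: a continuum of solutions.} Let $X$ be the space of real continuous $2\pi$-periodic functions with the supremum norm. Put $G_{k,\varphi}h=\cL_k^{-1}[h(\cdot+\varphi)]$. This is the convolution, for the normalized measure on the circle, with the kernel
\[
\sum_{j\in\Z}\frac{e^{ij(y+\varphi)}}{R(jk)}=\frac{2\pi}k\sum_{l\in\Z}K\Big(\frac{y+\varphi+2\pi l}k\Big).
\]
The kernel is positive and has mean one. Since $m\ge5$, it is of class $C^3$ in $(y,k,\varphi)$.

Let $X_0=\{\psi\in X:\hat\psi_1=0\}$, and let $\Pi:X\to X_0$ remove the Fourier modes $\pm1$. With $f(v)=\max\{v,0\}^p$, set
\[
w=\cos y+\psi,\qquad v=1+sw,\qquad N(s,w)=w\int_0^1f'(1+\tau sw)\,d\tau .
\]
For $s\ge0$ and $z=(\psi,\log k,\varphi)\in Z=X_0\times\R^2$, consider the equation
\begin{equation}\label{w}
w=G_{k,\varphi}N(s,w).
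\end{equation}
It is equivalent to $\mathcal F(s,z)=0$, where
\[
\mathcal F(s,z)=\Big(\psi-\Pi G_{k,\varphi}N,\ \ 2\,\widehat{(G_{k,\varphi}N)}_1-1\Big)\in X_0\times\mathbb C\simeq Z .
\]
The map $\mathcal T(s,z)=z-\mathcal F(s,z)$ is continuous and sends bounded sets to precompact sets.

At $s=0$ we have $\mathcal F=(\psi-pG_{k,\varphi}\psi,\ pe^{i\varphi}/R(k)-1)$. By \eqref{lin}, its zeros are the points with $\psi=0$, $k=k_0$ and $\varphi\in\Theta+2\pi\Z$. At $z_0=(0,\log k_0,\Theta)$ its derivative is block diagonal. The first block is $I-pG_{k_0,\Theta}$ on $X_0$, which is invertible by \eqref{lin} and the Fredholm alternative. The second block is $(x_1,x_2)\mapsto-x_1k_0R'(k_0)/R(k_0)+ix_2$, which is invertible because $\operatorname{Re}(R'/R)=(\log|R|)'>0$. Hence $z_0$ has index $\pm1$. Let $\cC$ be the component of the solution set through $(0,z_0)$.

At a point of $\cC$ with $s>0$ we have $v=G_{k,\varphi}f(v)$ and $\hat v_1=s/2\neq0$. Thus $v$ is a positive, smooth, nonconstant solution of \eqref{shift}. Taking means and using Jensen's inequality, and then taking maxima, we find
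\begin{equation}\label{mean}
\widehat{(v^p)}_0=\hat v_0\le1\le\max v .
\end{equation}

\emph{Step 2: on $\cC$, the function $w'$ has exactly two zeros in a period, both simple.} This holds whenever $s=0$, since then $w=\cos y$. By \eqref{w}, $w$ varies continuously in $C^2$ along $\cC$, so the property is open. At a limit point with $s>0$ we have $S(w')\le2$, and $w'$ takes both signs. Since $\cL_kw'=(pv^{p-1}w')(\cdot+\varphi)$, Lemma \ref{nodal} shows that the property holds there too. So it is also closed.

\emph{Step 3: on $\cC$ we have}
\begin{equation}\label{lock}
|\vartheta(k)-\varphi|<\pi .
\end{equation}
Let $\zeta=R(k)e^{-i\varphi}$. For $s=0$ we have $\zeta=p$. For $s>0$, equation \eqref{shift} gives $\widehat{(v^p)}_1=\zeta\hat v_1$. If $\zeta$ were a negative real number, then $g=v^p+|\zeta|v$ would satisfy $\hat g_1=0$. As $g'$ has the same sign as $w'$, this contradicts Step 2 and Lemma \ref{fourier}. Hence the continuous function $\vartheta(k)-\varphi$ never equals $\pm\pi$ on $\cC$. It vanishes at $(0,z_0)$, and \eqref{lock} follows.

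By \eqref{lock}, $(0,z_0)$ is the only point of $\cC$ with $s=0$. Therefore $\cC$ is unbounded.

\emph{Step 4: $\varphi\le2\pi$ at some point of $\cC$.} Suppose not. Then $\vartheta(k)>\pi$ on $\cC$ by \eqref{lock}. By \eqref{theta}, $k$ stays in a compact subset of $(0,\infty)$ and $\varphi$ is bounded. The kernels of $G_{k,\varphi}$ are then bounded in $C^3$. By \eqref{mean}, $v$ is uniformly bounded and $s\le2$.

Since $\cC$ is unbounded, it must contain a sequence with $\|w_i\|\to\infty$, and we may assume $s_i>0$. The functions $W_i=w_i/\|w_i\|$ satisfy $W_i=G_{k_i,\varphi_i}(Q_iW_i)$, where $Q_i=\int_0^1f'(1+\tau(v_i-1))\,d\tau$ is uniformly bounded. So a subsequence converges in $C^1$ to a function $W$ with $\|W\|=1$, $\hat W_1=0$ and $S(W')\le2$. By Lemma \ref{fourier}, $W\equiv1$ or $W\equiv-1$. But each $W_i$ has a zero by \eqref{mean}, a contradiction.

\emph{Step 5: conclusion.} Since $\cC$ is connected and $2\pi\le2\pi\ell<\Theta$, there is a point of $\cC$ with $\varphi=2\pi\ell$. It is not $(0,z_0)$, so $s>0$ there. The function $V(t)=v(kt)$ solves \eqref{ode}, and by Step 2 its minimal period is $T=2\pi/k$. The estimate on $\vartheta(k)$ is \eqref{lock}.

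Finally, $\pi<\vartheta(k)<mk/b$ gives $bT<2m$. We can write $V=E_b*g$, where $g\ge0$ is $T$-periodic and has mean at most $1$ by \eqref{mean}. Hence
\[
V\le\frac{bT}{1-e^{-bT}}\le1+bT\le1+2m .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Apply Proposition \ref{periodic} with $\ell=1,\dots,L$. The intervals $((2\ell-1)\pi,(2\ell+1)\pi)$ are disjoint, so the minimal periods are different. The function $|x|^{a+2i}(-\Delta)^iU_\ell$ is a positive multiple of the result of applying $2i$ of the factors of $\cL$ to $V_\ell$. That result is the convolution of $V_\ell^p$ with the remaining densities $E_\gamma$, so it is positive. The last assertion is contained in Proposition \ref{symbol}.
\end{proof}

\section{Entire solutions: proof of Theorem \ref{entire}}\label{s3}

Suppose first that $p>p_S$, so that $a<b$. Let $V$ be the profile of $U$, let $T$ be its minimal period, and put $q=pV^{p-1}$. We look for a solution $v=V-w$ of $v=K*v^p$ with $0\le w\le V$. This means
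\begin{equation}\label{front}
w=K*\mathcal N(w),\qquad \mathcal N(w)=V^p-(V-w)^p .
\end{equation}
The map $\mathcal N$ is increasing in $w$. Since $V$ is bounded away from zero, $qw-Cw^2\le\mathcal N(w)\le qw$.

\emph{Step 1: the linear problem.} Let $\mu_*=(b-a)/2$. For $0\le\mu\le\mu_*$, consider the operator $\phi\mapsto e^{\mu t}K*(qe^{-\mu t}\phi)$ on continuous $T$-periodic functions. It has a positive continuous kernel which depends continuously on $\mu$. By the Krein--Rutman theorem, its spectral radius $\rho(\mu)$ is the only eigenvalue with a positive eigenfunction $\phi_\mu$. Moreover, $\rho$ is continuous. We have $\rho(0)=p$, with eigenfunction $V$. By \eqref{lap}, \eqref{H} and the bound $V\le1+2m$, we have $\rho(\mu_*)<1$.

Let $\mu$ be the largest root of $\rho=1$ in $(0,\mu_*)$, and fix $\mu'\in(\mu,\min\{2\mu,\mu_*\})$. Then $\rho'=\rho(\mu')<1$. For $c>0$ put $h=ce^{-\mu t}\phi_\mu$ and $\tilde h=e^{-\mu't}\phi_{\mu'}$. These functions satisfy $K*(qh)=h$ and $K*(q\tilde h)=\rho'\tilde h$.

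\emph{Step 2: barriers.} Set $w^+=\min\{V,h\}$ and $w^-=\max\{h-M\tilde h,0\}$. Since $\mathcal N(w^+)\le\min\{V^p,qh\}$, we have $K*\mathcal N(w^+)\le w^+$.

For large $M$, the function $w^-$ is supported in a half-line $[t_1,\infty)$ with $t_1\ge0$ on which $h\le V$. Hence $w^-\le w^+$. Since $\mu'<2\mu$, we also have $C(w^-)^2\le C_1q\tilde h$, with $C_1$ independent of $M$. For large $M$ it follows that
\[
K*\mathcal N(w^-)\ge h-(M+C_1)\rho'\tilde h\ge h-M\tilde h .
\]
The left side is nonnegative, so $K*\mathcal N(w^-)\ge w^-$.

The iterates $w_0=w^+$, $w_{i+1}=K*\mathcal N(w_i)$ therefore decrease to a solution $w$ of \eqref{front} with $w^-\le w\le w^+$. Since $K>0$, the function $v_c=V-w$ satisfies $0<v_c<V$. It solves \eqref{ode}, and
\begin{equation}\label{exp}
v_c(t)=V(t)-ce^{-\mu t}\phi_\mu(t)\,(1+o(1))\quad\text{as }t\to+\infty .
\end{equation}

\emph{Step 3: regularity at the origin.} The inequality $w^+(t-T)\ge w^+(t)$ is preserved by the iteration. Thus $v_c(t-jT)$ decreases, as $j\to\infty$, to a periodic solution of $V_\infty=K*V_\infty^p$ with $0\le V_\infty<V$. This limit is continuous, so $\lambda=\max V_\infty/V<1$. The equation gives $\lambda\le\lambda^p$, whence $\lambda=0$. By Dini's theorem, $v_c(t)\to0$ as $t\to-\infty$.

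By Lemma \ref{decay}, $u_c=A|x|^{-a}v_c(\log|x|)$ is bounded, and by \eqref{tail} it is radially nonincreasing. So it extends to a positive smooth solution in $\R^n$. By \eqref{exp}, $u_c/U\to1$ at infinity.

\emph{Step 4: stability and multiplicity.} By \eqref{H},
\[
pu_c^{p-1}\le p(1+2m)^{p-1}P(a)|x|^{-2m}\le P(n/2-m)|x|^{-2m}.
\]
Stability follows from the Hardy--Rellich inequality $\int|(-\Delta)^{m/2}\eta|^2\ge P(n/2-m)\int|x|^{-2m}\eta^2$ (see \cite{Ya}).

If $v_c(\cdot+\tau)=v_{c'}$, then \eqref{exp} forces $\tau\in T\Z$ and $c'=ce^{-\mu\tau}$. Hence no two of the solutions with $1\le c<e^{\mu T}$ are related by rescaling. This proves (i).

Condition \eqref{H} is symmetric in $a$ and $b$. If $a>b$, we apply Steps 1--3 after the reflection $t\mapsto-t$. We obtain a solution with $v/V\to1$ at $-\infty$ and $v=O(e^{-bt})$ at $+\infty$. Since $a+b=n-2m$, this proves (ii). \qed

\section{Low orders: proof of Theorem \ref{rigid}}\label{s4}

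\begin{lemma}\label{conv}
Let $a\neq b$, and assume $m\le4$ or $|a-b|\le8$. Let $v\in C^{2m}(\R)$ be nonnegative and bounded, with $\cL v=v^p+g$, where $g$ is integrable and tends to zero at $\pm\infty$. Then $v$ has limits at $\pm\infty$, and they belong to $\{0,1\}$. If $g=0$ and both limits vanish, then $v=0$.
\end{lemma}

\begin{proof}
We may assume $a>b$. For $r=0,1,2,3$, let $I_r$ be the set of indices $0\le j\le m-1$ with $j\equiv r$ modulo $4$. By hypothesis, the intervals $(b_j,a_j)$ with $j\in I_r$ are disjoint. So for $\xi>0$ we have $\vartheta=\vartheta_0+\dots+\vartheta_3$, where
\[
\vartheta_r(\xi)=\sum_{j\in I_r}\int_{b_j}^{a_j}\frac{\xi\,dx}{x^2+\xi^2}\in\Big[0,\frac\pi2\Big),\qquad \vartheta_0>0 .
\]
Consider the rational function
\[
H(\lambda)=\prod_{j\in I_1}\frac{1+\lambda/a_j}{1+\lambda/b_j}\ \prod_{j\in I_2}\frac{1-\lambda/b_j}{1-\lambda/a_j}.
\]
It tends to a constant $d>0$ at infinity. After common factors are cancelled, its zeros and poles are simple and alternate along the real axis, beginning on the left with a zero. Hence all residues are positive, and
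\[
\lambda H(\lambda)=d\lambda+\sum_l r_l\Big(1-\frac{\gamma_l}{\lambda+\gamma_l}\Big),\qquad r_l>0,\quad\gamma_l\in\R\setminus\{0\}.
\]
The complex conjugate of $i\xi H(i\xi)$ is therefore the symbol of the operator
\[
\cM v(t)=-d\,v'(t)+\sum_l r_l\int_\R E_{\gamma_l}(s)\big(v(t)-v(t+s)\big)\,ds .
\]
Since $\arg H(i\xi)=-\vartheta_1-\vartheta_2$, for $\xi>0$ we get
\[
\operatorname{Re}\big(i\xi H(i\xi)R(\xi)\big)=-\xi\,|H(i\xi)|\,|R(\xi)|\sin(\vartheta_0+\vartheta_3)\le-c\,\xi^2
\]
with $c>0$. Here we used that $\vartheta_0+\vartheta_3$ lies in $(0,\pi)$, that it is comparable to $\xi$ near zero and to $1/\xi$ near infinity, and that $|R|$ grows at least quadratically. By Plancherel's theorem,
\begin{equation}\label{neg}
\int_\R\cL h\ \cM h\,dt\le-c\int_\R(h')^2dt\qquad\text{for real }h\in H^{2m}(\R).
\end{equation}

Let $F(v)=v^{p+1}/(p+1)$. By convexity,
\begin{equation}\label{pos}
v^p\,\cM v\ge\cM[F(v)]\quad\text{pointwise.}
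\end{equation}
Since $F(v)$ is bounded, the integral of the right side over $[-T,T]$ is bounded independently of $T$. By interior estimates, the derivatives of $v$ up to order $2m$ are bounded. As $g\in L^1$, we obtain $\int_{-T}^T\cL v\,\cM v\ge-C$.

Apply \eqref{neg} to $h=\eta_Tv$, where $\eta_T=1$ on $[-T,T]$, $\eta_T=0$ outside $[-T-1,T+1]$, and the derivatives of $\eta_T$ are bounded uniformly in $T$. On $[-T,T]$ we have $|\cM h-\cM v|\le Ce^{-b(T-|t|)}$. So $\int\cL h\,\cM h\ge-C$, and we conclude that $v'\in L^2(\R)$. Since $v''$ is bounded, $v'\to0$ at $\pm\infty$. Passing to the limit in $v=K*(v^p+g)$ shows that every limit value $\lambda$ of $v$ satisfies $\lambda=\lambda^p$. The set of limit values at each end is connected, which proves the first claim.

If $g=0$ and both limits vanish, then $v$ decays exponentially at both ends by Lemma \ref{decay} and its reflection, and so do its derivatives. Integrating \eqref{pos} over $\R$ gives $\int\cL v\,\cM v\ge0$. By \eqref{neg}, $v=0$.
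\end{proof}

\begin{proof}[Proof of Theorem \ref{rigid}]
Let $v(t)=A^{-1}e^{at}\bar u(e^t)$. By Jensen's inequality, $\cL v\ge v^p$. Let $\eta$ be a translate of $\eta_0^N$, where $\eta_0$ is a fixed cutoff function and $N\ge2mp/(p-1)$ is an integer. Integration by parts and H\"older's inequality give
\[
\int\eta\,\cL v\le C\int\eta^{1/p}v\le C\Big(\int\eta\,\cL v\Big)^{1/p}.
\]
So $\cL v$ and $v$ are bounded in $L^1$ on unit intervals. By interior estimates, $v$ is bounded on $(-\infty,-1]$ in case (i) and on $\R$ in case (ii).

In case (ii), $v$ solves \eqref{ode} and tends to $0$ at $-\infty$. By Lemma \ref{conv} it tends to $1$ at $+\infty$.

In case (i), \eqref{sym} gives $\cL v=v^p(1+O(e^{\delta t}))$. Multiply $v$ by a cutoff function which equals $1$ for $t\le-2$ and $0$ for $t\ge-1$. Lemma \ref{conv} applies to the product, so $v$ tends to $1$ or to $0$ at $-\infty$. In the first case \eqref{GS} holds. In the second, Lemma \ref{decay} and \eqref{sym} show that $u$ is bounded near the origin, and the singularity is removable.
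\end{proof}

\begin{remark}\label{weight}
Radial solutions of the Hardy--H\'enon equation $(-\Delta)^mu=|x|^\sigma u^p$, $\sigma>-2m$, are governed by \eqref{ode} with $a=(2m+\sigma)/(p-1)$ and $b=n-2m-a$. Suppose $b>0$ and $a\ne b$. For $m\le4$, Lemma \ref{conv} excludes nonconstant periodic profiles for all $n,p,\sigma$. For $m\ge5$, take $a=1$ and choose $k$ with $\sum_j\arctan(k/a_j)>2\pi$. Then $|\vartheta(k)|>2\pi$ for large $n$. With $p=|R(k)|$ and $\sigma=p-1-2m$, Proposition \ref{periodic} gives a nonconstant periodic profile.
\end{remark}

\section{Estimates of the symbol: proof of Proposition \ref{symbol}}\label{s5}

The derivative of the $j$-th term of $\vartheta$ has the sign of $(a-b)(a_jb_j-\xi^2)$. Hence $|\vartheta|$ is nondecreasing on $[0,\sqrt{ab}\,]$. We will also use the estimate
\begin{equation}\label{ratio}
\frac{P(a)}{P(\frac{a+b}2)}=\prod_{j=0}^{m-1}\Big(1-\frac{(a-b)^2}{(a_j+b_j)^2}\Big)\le\exp\Big(-\frac{m(a-b)^2}{(a+b+4m)^2}\Big).
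\end{equation}

\emph{Case (A).} Here $a=2m$ and $b=\lfloor2m/5\rfloor$. Put $x_j=b/2+j$ and $y_j=m+j$. For $m\ge120$ we have $x_0\le m/5$ and $x_0-\frac12\ge0.1925\,m$. We compare sums with integrals, using convexity for the upper bounds and monotonicity for the lower bound:
\begin{align*}
\sum_j\big(x_j^{-2}+y_j^{-2}\big)&\le\frac{m}{(x_0-\frac12)(x_0+m-\frac12)}+\frac m{(m-\frac12)(2m-\frac12)}\le\frac{4.87}m,\\
\sum_jx_j^{-3}&\le\frac1{2(0.1925\,m)^2},\\
\sum_j\big(x_j^{-1}-y_j^{-1}\big)&\ge\int_0^m\Big(\frac1{m/5+s}-\frac1{m+s}\Big)ds=\log3 .
\end{align*}
Let $\kappa=0.533\sqrt m$. Then $\log|R(2\kappa)|^2\le4.87\cdot0.533^2<1.384<\log4$, so $2\kappa<k_0$. Also $|R(\sqrt{ab})|^2\ge(1+b/a)(1+a/b)\ge4$, so $k_0\le\sqrt{ab}$. Using $x-x^3/3\le\arctan x\le x$ for $x\ge0$, we obtain
\[
\Theta\ge\vartheta(2\kappa)\ge\kappa\log3-\frac{\kappa^3}{6(0.1925\,m)^2}\ge0.5855\sqrt m-\frac{0.69}{\sqrt m}>6.35>2\pi .
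\]
The right side of \eqref{ratio} is at most $e^{-m/16}$, and $2(1+2m)<e^{m/16}$ for $m\ge120$. This gives \eqref{H}.

\emph{Case (B).} Here $a=4$, and $b\to\infty$ as $n\to\infty$. By the product formula for $\sinh$,
\[
\lim_{n\to\infty}|R(6)|^2=\prod_{l=2}^{m+1}\Big(1+\frac9{l^2}\Big)<\frac{\sinh3\pi}{30\pi}<66<p^2 .
\]
Since also $|R(\xi)|\ge\xi/4$, for large $n$ we have $6<k_0\le4p\le\sqrt{ab}$. Thus $\Theta\ge|\vartheta(6)|$, and
\[
\lim_{n\to\infty}|\vartheta(6)|=\sum_{l=2}^{m+1}\arctan\frac3l\ge\int_2^{22}\arctan\frac3x\,dx=\Big[x\arctan\frac3x+\frac32\log(x^2+9)\Big]_2^{22}>6.46 .
\]
Condition \eqref{H} holds for large $n$ because $P(a)=O(b^m)$, while $P(\frac{a+b}2)\ge(b/2)^{2m}$.

\emph{Case (C).} Here $a=2m\alpha$ and $b/(2m)\to\beta$, where $\alpha=1/(p-1)$ and $\beta=\nu-1-\alpha$. The assumptions on $\nu$ say that $\beta>0$ and $\beta\ne\alpha$. Taylor expansion and convergence of Riemann sums give, locally uniformly in $y\ge0$,
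\[
\log|R(2y\sqrt m)|^2\to Dy^2,\qquad \frac{\vartheta(2y\sqrt m)}{\sqrt m}\to y\log\frac{1+1/\beta}{1+1/\alpha},\qquad D=\frac1{\alpha(1+\alpha)}+\frac1{\beta(1+\beta)} .
\]
Since $|R|$ is increasing, $k_0/(2\sqrt m)\to(2\log p/D)^{1/2}$. Therefore
\[
\frac{\Theta}{\sqrt m}\to\Big(\frac{2\log p}D\Big)^{1/2}\,\Big|\log\frac{1+1/\beta}{1+1/\alpha}\Big|>0 .
\]
Finally, the right side of \eqref{ratio} decays exponentially in $m$, so \eqref{H} holds for large $m$. \qed

\end{document}
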